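\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tor}{\mathfrak{t}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Cells}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ind}{ind}

\title{Depths of discrete series in every residue characteristic}
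\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 22E35, 20G25}
\keywords{Discrete series, depth, formal degree, Bruhat--Tits building}

\begin{document}

\begin{abstract}
We determine which rational numbers occur as depths of discrete series representations of $G(F)$, where $G$ is an absolutely almost simple group that splits over an unramified extension of a non-archimedean local field $F$. There is no restriction on $F$, and the answer does not depend on it: a number occurs exactly when its denominator divides a degree of the Weyl group, with explicit exceptions in types $A$, $D$ and $E_6$.

The proof rests on an exact formula for the sum of the squares of the formal degrees of the discrete series of bounded depth. This sum is a rational function of the size of the residue field, and in characteristic zero it is also the volume of a set of elliptic coadjoint orbits.
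\end{abstract}

\maketitle

\section{Introduction}

Moy and Prasad \cite{MP1,MP2} attached to each irreducible smooth representation of a reductive $p$-adic group a rational number, its depth. When $p$ is large, the explicit constructions of supercuspidal representations show which values the depth can take. At small primes there are wildly ramified tori and further families of representations, and those constructions no longer answer the question. In this paper we find all depths of discrete series representations, at every prime, for simple groups that split over an unramified extension.

\subsection*{The tame case}

Let $F$ be a non-archimedean local field with residue field $\FF_q$ of characteristic $p$. Let $G$ be an absolutely almost simple group over $F$ that splits over an unramified extension, and let $W$ be its absolute Weyl group.

If $p \nmid |W|$, then Yu's construction \cite{Yu} yields every supercuspidal representation, by Kim \cite{Kim} for large $p$ and by Fintzen \cite{Fin1} in general. The depth of such a representation can be read from its Yu datum. There are similar descriptions for $\mathrm{GL}_n$ at all primes \cite{BK} and for classical groups when $p$ is odd \cite{Stevens}.

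Some particular depths are known to occur at all primes. The simple supercuspidal representations of Gross and Reeder \cite{GR} have depth $1/h$, with $h$ the Coxeter number. Reeder and Yu \cite{RY} construct representations from stable vectors in Moy--Prasad quotients. Fintzen and Romano \cite{FR} and Fintzen \cite{Fin2} show that the existence of such vectors over $\overline{\FF}_p$ is independent of $p$. This gives the depth $1/m$, for $m$ an elliptic regular number, after a finite unramified extension of $F$. For categorical representations of loop groups, Yang \cite[\S 4.5]{Yang} relates the denominators of depths to the degrees of $W$. The recent preprints \cite{Types,Constr} construct supercuspidal representations with no hypothesis on $p$. To our knowledge, the set of depths that occur has not been determined at small primes.

\subsection*{Removing the restriction on $p$}

Write ${}^eX_\ell$ for the type of $G$, where $e$ is the order of Frobenius on the Dynkin diagram. Let $\DD(G)$ be the set of positive integers that divide one of the degrees $d_1,\dots,d_\ell$ of $W$, with the following integers removed.
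\[
\begin{array}{l|l}
\text{type of } G & \text{integers removed}\\ \hline
{}^1A_{n-1} & \text{those that do not divide } n\\
{}^1D_n \ (n \text{ odd}),\ \ {}^2D_n \ (n \text{ even}) & \text{the largest odd integer} \le n\\
{}^1E_6 & 5 \text{ and } 8
\end{array}
\]
Our main result is Theorem \ref{thm:main}:
\begin{quote}
\emph{A rational number $r\ge 0$ is the depth of a discrete series representation of $G(F)$ if and only if its denominator lies in $\DD(G)$.}
\end{quote}
For example, over every local field the denominators for $E_8$ are $1,\dots,10$, $12$, $14$, $15$, $18$, $20$, $24$ and $30$. When $F$ has characteristic zero, we show that $\DD(G)$ is also the set of denominators of the depths of supercuspidal representations.

We do not construct the discrete series in question, but count them with weights. Let $d(\pi)$ be the formal degree and set
\[
S_G(r)=\sum_{\substack{\pi \text{ discrete series}\\ \dep(\pi)\le r}} d(\pi)^2 .
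\]
The depths are the points where $S_G$ jumps. For a compact group, $S_G(r)$ is computed by Burnside's formula for the order of a finite group. We prove an analogue for all $G$, as an alternating sum over the building. For instance, if $G$ is split and simply connected, the hyperspecial subgroups have volume one, and $n \ge 0$ is an integer, then
\[
S_G(n)=q^{n\dim G}\prod_{i=1}^{\ell}(q^{d_i}-1)(q^{d_i-1}-1).
\]
The alternating sum is a rational function of $q$, so a jump that is absent for large $p$ is absent for all $p$. This does not show that the other jumps survive for small $q$. For that we express $S_G(r)$ as a volume of elliptic coadjoint orbits, and exhibit an elliptic element of each allowed depth.

The Euler--Poincar\'e functions that we use go back to Kottwitz \cite{Kot2} and to Schneider and Stuhler \cite{SS}, who applied them to the formal degree of a single representation. The subdivision of the building, and the link between depth at most $r$ and a subset of the dual Lie algebra, come from the work of Bezrukavnikov, Kazhdan and Varshavsky on the Bernstein projector \cite{BKV}.

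Two questions are left open. We do not treat outer forms that split only over a ramified extension. We also prove that an allowed depth is attained by a \emph{supercuspidal} representation only when that depth is large and $F$ has characteristic zero.

The first part of the paper studies $S_G$. Section \ref{sec:buildings} collects facts about buildings and filtrations. In Section \ref{sec:sums} we prove the alternating formula, in Section \ref{sec:elliptic} we convert it into a volume, and in Section \ref{sec:field} we use it to compare local fields.

The second part locates the jumps. Section \ref{sec:tame} finds the possible denominators for large $p$. In Section \ref{sec:stable} we produce stable vectors over every finite field, and in Section \ref{sec:levi} we lift them to elliptic elements. Section \ref{sec:main} combines these results. The root system data that we need are in Appendix \ref{app}.

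\setcounter{tocdepth}{1}
\tableofcontents

\section{Buildings and Moy--Prasad filtrations}\label{sec:buildings}

In this section we fix notation and prove two lemmas on filtrations. General references are \cite{Tits,KP}.

Let $\OO$ be the ring of integers of $F$ and $\varpi$ a uniformizer. We normalize the valuation $v$ by $v(\varpi)=1$ and extend it to all finite extensions. The group $G$ is as in the introduction. Write $\Phi$ for its absolute root system, $X_\RR$ for the real span of $\Phi$, and $\delta$ for the automorphism of the based root system given by Frobenius.

For a point $x$ of the building $\BB=\BB(G)$, we have the Moy--Prasad subgroups $G_{x,r}$ and $G_{x,r+}$ of $G(F)$, and the lattices $\g_{x,s}$ and $\g_{x,s+}$ in the Lie algebra $\g$. On the dual space we put
\[
\g^*_{x,s}=\{Y\in\g^* : Y(\g_{x,(-s)+})\subset\varpi\OO\}.
\]
For $0\le r\le s$ we have $[G_{x,r+}:G_{x,s+}]=[\g_{x,r+}:\g_{x,s+}]$.

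The \emph{depth} of an irreducible smooth complex representation $\pi$ is the least $r\ge0$ such that $\pi^{G_{x,r+}}\neq0$ for some $x$. It is rational. Every smooth representation is the direct sum of one whose irreducible subquotients all have depth at most $r$ and one whose irreducible subquotients all have depth greater than $r$ \cite[1.2]{BKV}.

\subsection*{Cells}

Fix a rational number $r\ge 0$. As in \cite[\S 2]{BKV}, the facets of $\BB$ can be subdivided into convex open \emph{cells} with two properties. The group $G(F)$ permutes the cells with finitely many orbits, and for each affine root $\psi$ the half-apartment $\{\psi\le r\}$ is a subcomplex. The group $U_c=G_{x,r+}$ and the lattice $\g^*_{c,-r}=\g^*_{x,-r}$ then depend only on the cell $c$ containing $x$. If $c'$ is a face of $c$, then $U_{c'}\subset U_c$ and $\g^*_{c',-r}\supset\g^*_{c,-r}$.

We write $G_c$ for the stabilizer of $c$ in $G(F)$, and $\Cells$ for a set of representatives for the orbits of cells.

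\begin{lemma}\label{lem:factor}
Let $x$ be a cell of dimension zero, $c$ any cell, and $H(c)$ the smallest convex subcomplex containing $x$ and $c$. For each cell $c'$ of $H(c)$,
\[
U_{c'}=(U_{c'}\cap U_x)(U_{c'}\cap U_c).
\]
\end{lemma}

\begin{proof}
Choose $y\in c$ and an apartment containing $x$ and $c$, attached to a maximal split torus $S$. The complex $H(c)$ lies in this apartment, and in every half-apartment $\{\psi\le r\}$ that contains $x$ and $y$. So if $\psi(c')>r$, then $\psi(x)>r$ or $\psi(y)>r$.

Choose positive roots for $S$ that are nonnegative on $x-y$, and let $N^{\pm}$ be the corresponding opposite unipotent radicals. We have the Iwahori decomposition
\[
U_{c'}=(U_{c'}\cap N^+)(U_{c'}\cap Z_G(S))(U_{c'}\cap N^-).
\]
The first factor is generated by the affine root groups with positive gradient and $\psi(c')>r$. For these $\psi(x)\ge\psi(y)$, so $\psi(x)>r$ and the factor lies in $U_x$. In the same way the third factor lies in $U_c$. The middle factor is the same at all points of the apartment.
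\end{proof}

\subsection*{Depths of linear forms}

Suppose that $F$ has characteristic zero, so that the Killing form identifies $\g^*$ with $\g$. We call $Y\in\g^*$ \emph{regular} if its centralizer is a maximal torus, and \emph{elliptic} if that torus is also anisotropic. Set
\[
\dep_G(Y)=\sup\{s : Y\in\g^*_{x,s}\text{ for some }x\in\BB\}.
\]
On regular elements the supremum is attained, and $\dep_G$ is rational and locally constant \cite[\S 3]{AD}.

If $M\subset G$ is the centralizer of a torus $Z$, we identify $\m^*$ with the subspace of $\g^*$ fixed by $Z$, and define $\dep_M$ in the same way. For a split torus $T$ we have $\dep_T(Y)=\min_{\lambda\in X_*(T)}v(Y(d\lambda))$.

\begin{lemma}[{cf. \cite[\S 3]{AD}}]\label{lem:depth}
Depth is unchanged by a finite tame Galois extension $E/F$. If $M$ becomes a Levi subgroup of a parabolic subgroup over such an extension, then $\dep_G(Y)=\dep_M(Y)$ for $Y\in\m^*$.
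\end{lemma}

\begin{proof}
The points $x$ of the building over $E$ with $Y\in\g^*(E)_{x,s}$ form a closed, convex, Galois stable set. If this set is nonempty, it contains a point fixed by the Galois group. By tame descent, such a point lies in $\BB$ and satisfies $\g^*(E)_{x,s}\cap\g^*=\g^*_{x,s}$. The same argument applies to $M$.

For the second statement we may thus assume that $MN$ is a parabolic subgroup over $F$. Clearly $\dep_G(Y)\ge\dep_M(Y)$. Suppose that $Y\in\g^*_{x,s}$, and write $x=ny$ with $n\in N(F)$ and $y$ in the building of $M$. Then $n^{-1}Y\in\g^*_{y,s}$, and the restriction of $n^{-1}Y$ to $\m$ is $Y$. Hence $Y\in\m^*_{y,s}$.
\end{proof}

\section{Sums of formal degrees}\label{sec:sums}

In this section $F$ is arbitrary. We fix a Haar measure on $G(F)$ and a rational number $r\ge0$, and compute $S_G(r)$.

\subsection*{A resolution}

Let $\pi$ be irreducible of depth at most $r$. Let $C_*(\BB)$ be the augmented complex of oriented cellular chains. The elements $c\otimes u$ with $u\in\pi^{U_c}$ span a $G(F)$-stable subcomplex $C_*(\pi)\subset C_*(\BB)\otimes\pi$, where we take $C_{-1}(\pi)=\pi$. The next result is a form of the Schneider--Stuhler resolution \cite{SS,MS}. Our proof follows the method of Bestvina and Savin \cite{BS}.

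\begin{proposition}[{cf. \cite{BS}}]\label{prop:res}
The complex $C_*(\pi)$ is exact.
\end{proposition}

\begin{proof}
Each term is generated by vectors fixed by groups $U_c$. So all irreducible subquotients of the homology have depth at most $r$. Since each $U_c$ contains $U_x$ for a vertex $x$ of $c$, it suffices to show that the homology has no nonzero $U_x$-fixed vectors, for every cell $x$ of dimension zero.

Write $e_c$ for averaging over $U_c$. The complexes $H(c)$ of Lemma \ref{lem:factor} are contractible, and $H(c')\subset H(c)$ when $c'$ is a face of $c$. By induction on dimension, we can therefore find a contracting homotopy $h$ of $C_*(\BB)$ with $h(1)=x$ and with $h(c)$ supported on $H(c)$.

Let $u\in\pi^{U_c}$ and $c'\subset H(c)$. By Lemma \ref{lem:factor}, $e_{c'}u$ is the average of $u$ over $U_{c'}\cap U_x$. This group fixes $c'$ pointwise, so
\[
e_x(c'\otimes u)=e_x(c'\otimes e_{c'}u)\in C_*(\pi).
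\]
Thus $e_x(h\otimes1)$ preserves $C_*(\pi)$. A cycle $z \in C_*(\pi)$ fixed by $U_x$ satisfies $z=\partial\, e_x(h\otimes1)z$, so it is a boundary in $C_*(\pi)$.
\end{proof}

\subsection*{The alternating sum}

We will use two results from harmonic analysis, both valid in any characteristic.
\begin{enumerate}
\item The Plancherel formula \cite{Wal}: for $f\in C_c^\infty(G(F))$, we have $f(1)=\int\tr\pi(f)\,d\mu(\pi)$. The measure $\mu$ lives on the irreducible tempered representations. Its atoms are the discrete series, with masses $d(\pi)$.
\item Meyer's theorem \cite{Mey}, see also \cite{OS}: if $\pi$ is irreducible and tempered and $\pi'$ is in the discrete series, then $\Ext^i_{G(F)}(\pi,\pi')=0$ for $i>0$.
\end{enumerate}

\begin{proposition}[{cf. \cite[\S III.4]{SS}}]\label{prop:degree}
For $\pi$ irreducible and tempered, the sum
\begin{equation}\label{eq:e}
\sum_{c\in\Cells}(-1)^{\dim c}\,\frac{\dim\pi^{U_c}}{\vol(G_c)}
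\end{equation}
equals $d(\pi)$ if $\pi$ is a discrete series of depth at most $r$, and equals $0$ otherwise.
\end{proposition}

\begin{proof}
If $\dep(\pi)>r$, every term vanishes. Otherwise, let $\chi_c$ be the character of $G_c$ on $\pi^{U_c}$, twisted by the orientation character of $c$ and extended by zero. Set
\[
f=\sum_{c\in\Cells}(-1)^{\dim c}\vol(G_c)^{-1}\overline{\chi_c}.
\]
Then $f(1)$ is the sum \eqref{eq:e}. In degrees $i \ge 0$, the terms $C_i(\pi)$ are sums of compact inductions from the groups $G_c$, so they are projective. Proposition \ref{prop:res} and Frobenius reciprocity give
\[
\tr\pi'(f)=\sum_i(-1)^i\dim\Ext^i_{G(F)}(\pi,\pi')
\]
for every irreducible $\pi'$. The right side vanishes unless $\pi'$ has the same cuspidal support as $\pi$, and there are finitely many such $\pi'$. So only the atoms of $\mu$ contribute to the Plancherel formula for $f(1)$. By Meyer's theorem, a discrete series $\pi'$ contributes $d(\pi')$ if $\pi'\cong\pi$, and $0$ otherwise.
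\end{proof}

\begin{theorem}\label{thm:sum}
For every rational $r\ge0$,
\[
S_G(r)=\sum_{c\in\Cells}\frac{(-1)^{\dim c}}{\vol(G_c)\vol(U_c)}.
\]
\end{theorem}

\begin{proof}
Apply the Plancherel formula to
\[
f=\sum_{c\in\Cells}\frac{(-1)^{\dim c}}{\vol(G_c)\vol(U_c)}\,1_{U_c}.
\]
The trace $\tr\pi(f)$ is the sum \eqref{eq:e}, so the integral equals $S_G(r)$.
\end{proof}

Write $\Delta(G)$ for the set of depths of discrete series. It contains $0$, the depth of the Steinberg representation. For $r>0$ we have
\begin{equation}\label{eq:jump}
\sum_{\dep(\pi)=r}d(\pi)^2=S_G(r)-\sup_{r'<r}S_G(r').
\end{equation}
So $\Delta(G)$ is determined by the function $S_G$ on the rationals, even if $S_G$ is known only up to a positive constant.

\section{Elliptic elements}\label{sec:elliptic}

In this section $F$ has characteristic zero. We rewrite Theorem \ref{thm:sum} as an integral of a positive function.

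\subsection*{Measures}

An invariant top form $\omega$ on $G$ gives Haar measures on $G(F)$ and $\g$. They satisfy $\vol(G_{x,r+})=\vol(\g_{x,r+})$ for all $r\ge0$. For large $r$ this follows from the exponential map, and for the remaining $r$ from the equality of indices.

Give $\g^*$ the measure $q^{\dim G}|\omega^*|$, where $\omega^*$ is the dual form. Then $\vol(\g^*_{c,-r})=\vol(U_c)^{-1}$, and Theorem \ref{thm:sum} becomes
\begin{equation}\label{eq:phi}
S_G(r)=\int_{\g^*}\varphi_r,\qquad\text{where}\quad\varphi_r=\sum_{c\in\Cells}\frac{(-1)^{\dim c}}{\vol(G_c)}\,1_{\g^*_{c,-r}}.
\end{equation}

For a maximal torus $T$, a top form $\omega_T$ gives measures $dt$ on $T(F)$ and $dY$ on $\tor^*$. Let $D(Y)$ be the determinant, relative to $\omega/\omega_T$, of the form $(A,B)\mapsto Y([A,B])$ on $\g/\tor$. It is nonzero for regular $Y$. The regular elements of the spaces $\tor^*$ give local coordinates on the space of regular $G(F)$-orbits. In these coordinates the Weyl integration formula reads
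\begin{equation}\label{eq:weyl}
\int_{\g^*}\varphi=q^{\dim G}\int_{\text{orbits}}|D(Y)|\left(\int_{G(F)/T(F)}\varphi(gY)\,\frac{dg}{dt}\right)dY.
\end{equation}
We define a measure $\nu$ on the space of elliptic orbits by
\[
d\nu=q^{\dim G}\,|D(Y)|\,\vol(T(F))^{-1}\,dY.
\]
It does not depend on $\omega_T$, and it is positive on nonempty open sets.

\subsection*{Orbital integrals}

The following computation is modelled on \cite[\S 2]{Kot2}.

\begin{lemma}\label{lem:orbital}
Let $Y$ be regular with centralizer $T$. The inner integral in \eqref{eq:weyl}, for $\varphi=\varphi_r$, is $\vol(T(F))^{-1}$ if $Y$ is elliptic and $\dep_G(Y)\ge-r$. Otherwise it is $0$.
\end{lemma}

\begin{proof}
The set $\BB_Y=\{x: Y\in\g^*_{x,-r}\}$ is a convex subcomplex of $\BB$, stable under $T(F)$. It is nonempty exactly when $\dep_G(Y)\ge -r$. The integral equals
\[
\sum_{c}\frac{(-1)^{\dim c}}{\vol(T(F)\cap G_c)},
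\]
where $c$ runs over the $T(F)$-orbits of cells of $\BB_Y$. There are finitely many of these, because the orbit of $Y$ is closed.

Let $a$ be the split rank of $T$, and choose a discrete cocompact subgroup $\Lambda\cong\ZZ^a$ of $T(F)$. It acts freely on the cells. The $T(F)$-orbit of $c$ splits into $\vol(T(F)/\Lambda)/\vol(T(F)\cap G_c)$ orbits under $\Lambda$. So the sum is the Euler characteristic of the finite complex $\Lambda\backslash\BB_Y$, divided by $\vol(T(F)/\Lambda)$. If $\BB_Y$ is nonempty then it is contractible, and $\Lambda\backslash\BB_Y$ has the homotopy type of an $a$-dimensional torus. Its Euler characteristic is $1$ if $a=0$ and $0$ if $a>0$.
\end{proof}

\begin{theorem}\label{thm:volume}
The number $S_G(r)$ is the $\nu$-measure of the set of elliptic orbits of depth at least $-r$. A rational number $r>0$ lies in $\Delta(G)$ if and only if $\g^*$ contains an elliptic element of depth $-r$.
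\end{theorem}

\begin{proof}
The first statement follows from \eqref{eq:phi}, \eqref{eq:weyl} and Lemma \ref{lem:orbital}. Hence \eqref{eq:jump} is the measure of the set of elliptic orbits of depth exactly $-r$. This set is open, so its measure is positive exactly when it is nonempty.
\end{proof}

\begin{corollary}\label{cor:inner}
Let $G'$ be an inner form of $G$, with the Haar measure obtained by transferring $\omega$. Then $S_{G'}=S_G$, and hence $\Delta(G')=\Delta(G)$.
\end{corollary}

\begin{proof}
Elliptic maximal tori transfer between inner forms \cite[\S 10]{Kot1}, so the stable classes of elliptic elements of $G$ and $G'$ correspond. The number of rational orbits in the stable class of $Y$ is the order of the image of $H^1(F,T_{\mathrm{sc}})\to H^1(F,T)$. It is therefore the same for both groups. Stable conjugacy identifies the centralizers and preserves the density of $\nu$.

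By Steinberg's theorem, the inner twist can be defined over the maximal unramified extension, and stably conjugate elements become conjugate there. So they have the same depth by Lemma \ref{lem:depth}.
\end{proof}

\section{Changing the local field}\label{sec:field}

In this section $F$ is again arbitrary. The \emph{local index} of $G$ is its affine Dynkin diagram over the maximal unramified extension, together with the action of Frobenius. It depends only on the isogeny class of $G$. For groups that split over an unramified extension, the same local indices occur over every local field \cite[\S 4]{Tits}.

Let $G(F)^0$ be the subgroup generated by the parahoric subgroups. It has finite index in $G(F)$. We give the pro-unipotent radical of an Iwahori subgroup volume one.

\begin{proposition}\label{prop:rational}
For each local index and each rational $r\ge0$ there is a function $R_r\in\QQ(t)$ with the following property. For every group $G$ with this index, over any local field with residue field $\FF_q$,
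\[
S_G(r)=[G(F):G(F)^0]^{-1}R_r(q).
\]
In particular, $\Delta(G)$ depends only on the local index and on $q$.
\end{proposition}

\begin{proof}
A closed alcove $\overline{C}$ is a fundamental domain for $G(F)^0$, and the stabilizer in $G(F)^0$ of a cell containing $x$ is $G_{x,0}$. Splitting the $G(F)$-orbits in Theorem \ref{thm:sum} into $G(F)^0$-orbits gives
\[
[G(F):G(F)^0]\,S_G(r)=\sum_{c\subset\overline{C}}\frac{(-1)^{\dim c}}{\vol(G_{c,0})\vol(U_c)}.
\]
For $x\in\overline{C}$, let $L_x$ be the reductive quotient of $G_{x,0}$, and let $N_x$ be its number of positive absolute roots. Then $\vol(G_{x,0+})=q^{-N_x}$. Moreover $[G_{x,0+}:G_{x,r+}]=q^{n_x(r)}$, where
\[
n_x(r)=\ell\lfloor r\rfloor+\#\{\psi: 0<\psi(x)\le r\}
\]
and $\psi$ runs over the affine roots over the maximal unramified extension. So the sum equals
\begin{equation}\label{eq:R}
\sum_{c\subset\overline{C}}(-1)^{\dim c}\,\frac{q^{2N_c+n_c(r)}}{|L_c(\FF_q)|}.
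\end{equation}

The simplex $\overline{C}$ is the set of Frobenius fixed points in an alcove over the maximal unramified extension. It is determined by the local index, as are the functions $N_x$ and $n_x(r)$ and the polynomial in $q$ that gives $|L_x(\FF_q)|$. Finally, \eqref{eq:R} is unchanged when cells are subdivided, so it does not depend on the choice of cells.
\end{proof}

The next formula is not needed for the main theorem.

\begin{corollary}
For all $G$ we have $S_G(r+1)=q^{\dim G}S_G(r)$. If $G$ is split and simply connected, and the measure is rescaled so that $\vol(G(\OO))=1$, then
\[
S_G(0)=\prod_{i=1}^\ell(q^{d_i}-1)(q^{d_i-1}-1).
\]
\end{corollary}

\begin{proof}
The first claim holds because $n_x(r+1)=n_x(r)+\dim G$.

For the second, the faces of $\overline{C}$ correspond to the proper subsets $J$ of the affine diagram. We have $|L_J(\FF_q)|=q^{N_J}(q-1)^\ell W_J(q)$, with $W_J(t)$ the Poincar\'e polynomial. Steinberg's identity \cite[\S 1]{Ste} and Bott's formula \cite{Bott} give
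\[
\sum_J\frac{(-1)^{|J|}}{W_J(t^{-1})}=\frac{1}{W_{\mathrm{aff}}(t)}=\frac{\prod_i(1-t^{d_i-1})}{W(t)}.
\]
Hence \eqref{eq:R}, for $r=0$, equals $\prod_i(q^{d_i-1}-1)/(q^{d_i}-1)$. The rescaling multiplies each formal degree by $\prod_i(q^{d_i}-1)$.
\end{proof}

\section{Tame tori}\label{sec:tame}

We now find the possible denominators when $p$ is large.

\begin{lemma}\label{lem:pair}
Suppose that $F$ has characteristic zero and $p\nmid|W|$. If an elliptic element has depth $-r$ with denominator $m$, then there are $w\in W$ and $\sigma\in W\delta$ such that
\begin{enumerate}
\item $w$ has an eigenvalue of order $m$ on $X_\RR \otimes \mathbb{C}$,
\item $\sigma$ normalizes $\langle w\rangle$, and
\item $w$ and $\sigma$ have no common nonzero fixed vector in $X_\RR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the centralizer of the elliptic element $Y$, and $E$ its splitting field. Inertia acts on $X^*(T)$ through $W$, so $E/F$ is tame. A generator of inertia acts by some $w\in W$ of order $e$, and a Frobenius element acts by some $\sigma\in W\delta$. Statement (2) is clear, and (3) says that $T$ is anisotropic.

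By Lemma \ref{lem:depth}, $\dep_T(Y)=-r$ over $E$. Thus $re \in \ZZ$, and for a uniformizer $\varpi_E$ of $E$ the element $\varpi_E^{re}Y$ lies in $X^*(T)\otimes\OO_E$ and has nonzero reduction. The generator of inertia fixes $Y$ and acts on $(\varpi_E)/(\varpi_E^2)$ by a primitive $e$-th root of unity. So the reduction is an eigenvector of $w$ with an eigenvalue of order $m$. Since $p\nmid e$, statement (1) follows.
\end{proof}

\begin{lemma}\label{lem:weyl}
Suppose that $G$ is not of type ${}^1A$. If $w$ and $\sigma$ satisfy (1), (2) and (3), then $m\in\DD(G)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.4]{Spr}, condition (1) implies that $m$ divides a degree. It remains to exclude the removed integers.

Suppose that $G$ has type ${}^1D_n$ with $n$ odd or ${}^2D_n$ with $n$ even, so that $-1\notin W\delta$. Let $m$ be the largest odd integer at most $n$. We view $w$ and $\sigma$ as signed permutations. Negative cycles only have eigenvalues of even order, and $2m>n$, so $w$ has a positive cycle of length $m$. If $n=m+1$, then $w$ fixes the remaining basis vector, since it has an even number of negative cycles.

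The fixed space of $w$ therefore has one basis vector for each cycle, with entries $\pm1$ on that cycle. The cycles have different lengths, so $\sigma$ preserves the line through each of these vectors. By (3) it negates them. Then $-\sigma$ fixes a vector with all entries $\pm1$, so $-\sigma\in W$. This contradicts $-1\notin W\delta$.

Now suppose that $G$ has type ${}^1E_6$. We use the list of conjugacy classes in \cite{Car}. If $m=8$, then $w$ is a Coxeter element of a Levi subsystem $\Psi$ of type $D_5$. If $m=5$, then $w$ is a Coxeter element of a Levi subsystem of type $A_4$ or $A_4\times A_1$. In that case the $A_4$ is spanned by the eigenvectors of $w$ with eigenvalues of order $5$. The roots orthogonal to it form an $A_1$, and we let $\Psi$ be the resulting Levi subsystem $A_4\times A_1$.

In both cases $w$ and $\sigma$ preserve the line orthogonal to $\Psi$. This line is spanned by a conjugate of a fundamental weight that is moved by the diagram automorphism. No element of $W$ negates such a weight. So $w$ and $\sigma$ both fix the line, contradicting (3).
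\end{proof}

\section{Stable vectors over finite fields}\label{sec:stable}

Let $\Psi$ be an irreducible based root system with height function $\hgt$, and let $m\ge2$. Let $H$ be the pinned adjoint group over $\overline{\FF}_q$ with root system $\Psi$. Let $L\subset H$ be generated by the maximal torus and the root groups with $\hgt(\alpha)\equiv0\pmod m$. It acts on the sum of the root spaces with $\hgt(\alpha)\equiv1\pmod m$, and we write $V$ for the dual of that sum. An automorphism of the Dynkin diagram gives a quasi-split $\FF_q$-structure on $H$, and hence $\FF_q$-structures on $L$ and $V$.

A vector is \emph{stable} if its $L$-orbit is closed and its stabilizer is finite. By the Hilbert--Mumford criterion, this means that it has a negative weight for every nontrivial cocharacter of $L$. We need stable vectors that are defined over $\FF_q$, however small $q$ may be.

\begin{definition}
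The pair $(\Psi,m)$ is \emph{basic} if $m$ is the Coxeter number of $\Psi$, or if it is one of
\[
(G_2,3),\ (F_4,8),\ (E_6,9),\ (E_7,14),\ (E_8,15),\ (E_8,20),\ (E_8,24).
\]
\end{definition}

For a basic pair, $m$ is the order of an elliptic element of the Weyl group of $\Psi$ whose powers permute the roots freely; see the tables in \cite[\S 7]{RLYG}. For such $m$, Fintzen and Romano prove that $V$ has stable vectors over $\overline{\FF}_q$, in every characteristic \cite[Theorem 4.2]{FR}.

\begin{proposition}\label{prop:stable}
The space $V(\FF_q)$ contains a stable vector in each of the following cases.
\begin{enumerate}
\item The pair $(\Psi,m)$ is basic.
\item The pair is $(D_4,4)$, and Frobenius acts on the diagram with order three.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $e_i$ be the exponents of $\Psi$. The heights of the roots, together with one zero for each simple root, form the union of the strings $-e_i,\dots,e_i$. Counting residues in each string gives
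\[
\dim V-\dim L=\#\{i: m\mid e_i+1\}-\#\{i: m\mid e_i\}.
\]
For a basic pair the first term is $1$ and the second is $0$.

Let $\mathbb{G}_m$ act on $V$ by scaling. A stable vector has finite stabilizer in $L$, and some homogeneous invariant of positive degree is nonzero on it. So its stabilizer in $L\times\mathbb{G}_m$ is finite, and its orbit under that group is open in $V$. Since $V$ is irreducible, the stable vectors form a single orbit of the connected group $L\times\mathbb{G}_m$. This orbit is preserved by Frobenius, so it has a rational point by Lang's theorem.

(2) Let $\alpha_0$ be the central simple root, let $\alpha_1,\alpha_2,\alpha_3$ be the others, and let $\beta$ be the sum of all four. The roots of $L$ are $\pm\beta$. The roots of height $1$ modulo $4$ fall into the pairs $\{\alpha_0,\alpha_0+\beta\}$ and $\{\alpha_i-\beta,\alpha_i\}$ for $i=1,2,3$. So $V=V_0\oplus V_1\oplus V_2\oplus V_3$, where $V_i$ is a two-dimensional irreducible representation with weights $\epsilon_i\pm\beta/2$. The $\epsilon_i$ sum to zero, and together with $\beta$ they span $\Psi\otimes\QQ$.

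A nonzero vector in $V_i$ determines a point of the flag variety $\PP^1$ of $L$. We claim that $(u_0,u_1,u_2,u_3)$ is stable if it determines four distinct points. A cocharacter has weights $c_i\pm a$ on $V_i$, with $a\ge0$ and $\sum c_i=0$. The least weight occurring in $u_i$ is $c_i-a$, except for at most one $i$. So the four least weights have sum at most $-2a$. If none is negative, then $a=0$ and all $c_i=0$, and the cocharacter is trivial.

Frobenius preserves $V_0$ and permutes $V_1,V_2,V_3$ cyclically. Take $u_0 \neq 0$ rational. Take $u_1\in V_1(\FF_{q^3})$ whose point is not in $\PP^1(\FF_q)$, and let $u_2$ and $u_3$ be its conjugates.
\end{proof}

\section{Elliptic elements from twisted Levi subgroups}\label{sec:levi}

In this section $F$ has characteristic zero and $G$ is quasi-split. A subsystem $\Psi\subset\Phi$ is a \emph{Levi subsystem} if it contains every root in its span.

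\begin{definition}\label{def:witness}
A \emph{witness} for $m$ is a Levi subsystem $\Psi$ together with an element $\sigma\in W\delta$. We require that $\sigma$ preserves $\Psi$, that it fixes no nonzero vector orthogonal to $\Psi$, and that one of the following holds:
\begin{enumerate}
\item $m=1$ and $\Psi$ is empty;
\item $(\Psi,m)$ is basic;
\item $(\Psi,m)=(D_4,4)$ and $\sigma$ induces a diagram automorphism of $\Psi$ of order three.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:exist}
Suppose that $m$ has a witness. For each $r>0$ with denominator $m$, the space $\g^*$ contains an elliptic element of depth $-r$.
\end{proposition}

\begin{proof}
The group $G$ has a reductive model over $\OO$. By Lang's theorem and the lifting of tori, this model has a maximal torus on whose characters Frobenius acts by $\sigma$. Let $Z$ be the largest subtorus killed by $\Psi$, and let $M$ be its centralizer. Then $Z$ is anisotropic. The group $M$ has a reductive model over $\OO$ and root system $\Psi$, and it becomes a Levi subgroup over an unramified extension. By Lemma \ref{lem:depth}, $\dep_G=\dep_M$ on $\m^*$. The elements of $\m^*$ that are regular in $\g^*$ are dense in $\m^*$.

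If $m=1$, then $M=Z$ is an unramified anisotropic maximal torus. Its elements of depth $-r$ form a nonempty open subset of $\m^*$, and we choose a regular one.

Suppose that $m\ge2$. Choose a Borel subgroup and a maximal torus of $M$ over $\OO$. Let $x_0$ be the hyperspecial point given by the model, and let $\check\rho$ be half the sum of the positive coroots. Then $x=x_0+r\check\rho$ is a point of the reduced building of $M$ over $F$.

At $x$, an affine root with gradient $\alpha$ takes a value in $r\hgt(\alpha)+\ZZ$. It can take the value $0$ exactly when $\hgt(\alpha)\equiv0 \pmod m$, and the value $r$ exactly when $\hgt(\alpha)\equiv1\pmod m$. The torus does not contribute at the non-integral level $r$. Comparing Chevalley bases, we find that
\[
\m^*_{x,-r}/\m^*_{x,(-r)+}=V(\FF_q),
\]
and that the reductive quotient of $M$ at $x$ acts through $L$. Here $L$ and $V$ are as in Section \ref{sec:stable}, with the $\FF_q$-structure given by the diagram automorphism induced by $\sigma$. By Proposition \ref{prop:stable} we can choose $Y\in\m^*_{x,-r}$, regular in $\g^*$, whose image $\overline{Y}$ in $V$ is stable.

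We claim that $x$ is the only point $y$ of the reduced building of $M$ with $Y\in\m^*_{y,-r}$. Pass to an unramified extension that splits $M$, and choose an apartment containing $x$ and $y$. Decompose $Y$ into weight vectors for the corresponding torus. The component of weight $\gamma$ survives in $\overline{Y}$ exactly when its level at $x$ is $-r$. Its level at $y$ is then $-r+\langle\gamma,y-x\rangle$. So $\langle\gamma,y-x\rangle\ge0$ for every weight $\gamma$ of $\overline{Y}$. These inequalities define a rational cone, which is zero by the Hilbert--Mumford criterion. Hence $y=x$.

Since $\overline{Y}\ne0$, the claim shows that $\dep_M(Y)=-r$. The centralizer $T$ of $Y$ contains $Z$, so it lies in $M$. By the claim, $T(F)$ fixes $x$, and so it has bounded image in the adjoint group of $M$. As $Z$ is anisotropic, $T$ is anisotropic.
\end{proof}

\section{Depths of discrete series}\label{sec:main}

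We can now prove the main theorem.

\begin{theorem}\label{thm:main}
Let $F$ be a non-archimedean local field, and let $G$ be an absolutely almost simple group over $F$ that splits over an unramified extension. A rational number $r\ge0$ is the depth of a discrete series representation of $G(F)$ if and only if its denominator lies in $\DD(G)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:rational}, we may assume that $F$ has characteristic zero, and we may change $G$ by an isogeny. By Corollary \ref{cor:inner}, we may replace $G$ by any inner form.

In type ${}^1A_{n-1}$ we take the norm one group of a central division algebra of degree $n$. This group is compact, and its filtration jumps exactly at the multiples of $1/n$. So $\Delta(G)=\frac1n\ZZ_{\ge0}$.

In the other types we take $G$ quasi-split. Let $\Delta'$ be the set of $r\ge0$ with denominator in $\DD(G)$. Each element of $\DD(G)$ has a witness by Proposition \ref{prop:witness}. So Proposition \ref{prop:exist} and Theorem \ref{thm:volume} give $\Delta'\subset\Delta(G)$.

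Conversely, let $r>0$ be a rational number outside $\Delta'$, and let $r'$ be the largest element of $\Delta'$ below $r$. For a prime $p'\nmid|W|$, consider a group over $\QQ_{p'}$ with the same local index as $G$. By Theorem \ref{thm:volume} and Lemmas \ref{lem:pair} and \ref{lem:weyl}, it has no discrete series with depth in $(r',r]$. Thus $R_r(p')=R_{r'}(p')$ for infinitely many $p'$, and so $R_r=R_{r'}$. It follows that $S_G(r)=S_G(r')$, and $r\notin\Delta(G)$.
\end{proof}

\subsection*{Supercuspidal representations}

The last result combines Theorem \ref{thm:main} with the argument by which Beuzart-Plessis \cite{BP} proves that supercuspidal representations exist.

\begin{corollary}
Suppose that $F$ has characteristic zero. Every sufficiently large rational number with denominator in $\DD(G)$ is the depth of a supercuspidal representation. Hence $\DD(G)$ is exactly the set of denominators of the depths of supercuspidal representations of $G(F)$.
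\end{corollary}

\begin{proof}
There are finitely many classes modulo $\ZZ$ to consider. Fix $r_0>0$ in one of them. By Theorems \ref{thm:main} and \ref{thm:volume}, there is an elliptic $Y\in\g^*_{x,-r_0}$ of depth $-r_0$. Choose an integer $b>0$ so that every element of $Y+\g^*_{x,b}$ is elliptic of depth $-r_0$. For a large integer $k$, put $r=r_0+k$ and $s=k-b$. Then every element of the coset
\[
\Xi=\varpi^{-k}Y+\g^*_{x,-s}
\]
is elliptic of depth $-r$.

Fix a character $\eta$ of $F$ that is trivial on $\varpi\OO$ but not on $\OO$. For $k$ large, the exponential map carries $\g_{y,t+}$ bijectively to $G_{y,t+}$ for all $y$ and all $t\ge s$. By the Campbell--Hausdorff formula, $\chi(\exp A)=\eta(\varpi^{-k}Y(A))$ is then a character of $K=G_{x,s+}$. It is trivial on $G_{x,r+}$.

Let $\mathfrak{a} \subset \g$ be a subspace or a lattice. If $\chi$ is trivial on $\exp(\g_{x,s+}\cap\mathfrak{a})$, then by duality $\Xi$ meets the annihilator of $\mathfrak{a}$. This cannot happen when $\mathfrak{a}$ is the Lie algebra of the unipotent radical $N$ of a proper parabolic subgroup, because the annihilator is then the parabolic subalgebra, which has no elliptic elements. Nor can it happen when $\mathfrak{a}=\g_{y,t+}$ with $s\le t<r$, because the annihilator is then $\g^*_{y,-t}$.

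By Mackey's formula, the compact induction $\ind_K^{G(F)}\chi$ has no nonzero coinvariants under any such $N(F)$ or $G_{y,t+}$. Let $\pi$ be an irreducible quotient. Then $\pi$ is supercuspidal and has depth at least $r$. It contains $\chi$, so its depth is exactly $r$.

The final statement follows because supercuspidal representations of $G(F)$ are in the discrete series.
\end{proof}

\appendix

\section{Levi subsystems}\label{app}

This appendix supplies the witnesses of Definition \ref{def:witness}.

\begin{proposition}\label{prop:witness}
If $G$ is not of type ${}^1A$, then each $m\in\DD(G)$ has a witness.
\end{proposition}

\begin{proof}
For $m=1$, take for $\sigma$ a twisted Coxeter element, which has no nonzero fixed vector \cite[\S 7]{Spr}. Assume now that $m\ge2$.

\emph{The case $-1\in W\delta$.} Take $\sigma=-1$. We only need a Levi subsystem $\Psi$ with $(\Psi,m)$ basic. We take $\Psi=A_{m-1}$ whenever $\Phi$ has a Levi subsystem of that type. The table gives the range of such $m$, and a choice of $\Psi$ for each other divisor of a degree.
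\[
\begin{array}{c|c|l}
\Phi & \Psi=A_{m-1} & \text{remaining } m \text{ and } \Psi\\ \hline
A_\ell & m\le\ell+1 & \text{none}\\
B_\ell,\ C_\ell & m\le\ell & 2k: B_k,\ C_k\\
D_\ell & m\le\ell & 2k: D_{k+1}\\
G_2 & m=2 & 3,6: G_2\\
F_4 & m\le3 & 4: B_2;\quad 6: B_3;\quad 8,12: F_4\\
E_6 & m\le6 & 8: D_5;\quad 9,12: E_6\\
E_7 & m\le7 & 8: D_5;\quad 9,12: E_6;\quad 10: D_6;\quad 14,18: E_7\\
E_8 & m\le8 & 9,12: E_6;\quad 10: D_6;\quad 14,18: E_7;\quad 15,20,24,30: E_8
\end{array}
\]
The types that remain are ${}^1D_n$ with $n$ odd, ${}^2D_n$ with $n$ even, ${}^3D_4$ and ${}^1E_6$.

\emph{Types ${}^1D_n$ and ${}^2D_n$.} The coset $W\delta$ consists of the signed permutations whose number of sign changes has a given parity. Either $m\le n-2$, or $m=2k$ with $2\le k\le n-1$.

In the first case, take $\Psi=A_{m-1}$ on the first $m$ coordinates. Let $\sigma$ act by $-1$ on these coordinates. On the other $n-m\ge2$ coordinates, let it be one negative cycle or a product of two, according to the parity required.

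In the second case, take $\Psi=D_{k+1}$ on the first $k+1$ coordinates, where $D_3=A_3$. Let $\sigma$ act by $-1$ on the other coordinates, and also change the sign of the first coordinate if the parity requires it.

\emph{Type ${}^3D_4$.} Here $m\in\{2,3,4,6\}$. For $m=4$ or $6$, take $\Psi=\Phi$ and $\sigma=\delta$. For $m=3$, take $\sigma=\delta$ and let $\Psi$ be the set of roots fixed by $\delta$, which is an $A_2$ spanning the fixed space. For $m=2$, let $\Psi$ consist of the highest root and its negative. The orthogonal complement is spanned by the three outer simple roots. If $s$ is the reflection in one of them, then $\sigma=s\delta$ acts on them as a negative $3$-cycle.

\emph{Type ${}^1E_6$.} Here $m\in\{2,3,4,6,9,12\}$. For $m=9$ or $12$, take $\Psi=\Phi$ and $\sigma=1$. For $m=2,3,6$, take $\Psi=A_1,A_2,A_5$. The roots orthogonal to $\Psi$ form a system of type $A_5$, $A_2\times A_2$, $A_1$ respectively, which spans the orthogonal complement. Let $\sigma$ be a Coxeter element of that system.

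For $m=4$, let $\Psi$ be the $D_4$ spanned by the central node and its neighbors. Let $\sigma\in W$ induce a rotation of order three of the affine diagram. It acts on $\Psi$ by a diagram automorphism of order three. It has three orbits on the seven nodes, which satisfy a single linear relation, so its fixed space in $X_\RR$ has dimension two. Its fixed space in the span of $\Psi$ also has dimension two. So it fixes no nonzero vector orthogonal to $\Psi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} J. D. Adler and S. DeBacker, \emph{Some applications of Bruhat--Tits theory to harmonic analysis on the Lie algebra of a reductive $p$-adic group}, Michigan Math. J. \textbf{50} (2002), 263--286.

\bibitem{BS} M. Bestvina and G. Savin, \emph{Bounded contractions for affine buildings}, Proc. Amer. Math. Soc. \textbf{148} (2020), 875--883.

\bibitem{BP} R. Beuzart-Plessis, \emph{A short proof of the existence of supercuspidal representations for all connected reductive $p$-adic groups}, Pacific J. Math. \textbf{282} (2016), 27--34.

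\bibitem{BKV} R. Bezrukavnikov, D. Kazhdan and Y. Varshavsky, \emph{On the depth $r$ Bernstein projector}, Selecta Math. \textbf{22} (2016), 2271--2311.

\bibitem{Bott} R. Bott, \emph{An application of the Morse theory to the topology of Lie-groups}, Bull. Soc. Math. France \textbf{84} (1956), 251--281.

\bibitem{BK} C. J. Bushnell and P. C. Kutzko, \emph{The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups}, Ann. of Math. Stud. 129, Princeton Univ. Press, 1993.

\bibitem{Car} R. W. Carter, \emph{Conjugacy classes in the Weyl group}, Compositio Math. \textbf{25} (1972), 1--59.

\bibitem{Fin1} J. Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. \textbf{193} (2021), 303--346.

\bibitem{Fin2} J. Fintzen, \emph{On the Moy--Prasad filtration}, J. Eur. Math. Soc. \textbf{23} (2021), 4009--4063.

\bibitem{FR} J. Fintzen and B. Romano, \emph{Stable vectors in Moy--Prasad filtrations}, Compos. Math. \textbf{153} (2017), 358--372.

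\bibitem{GR} B. H. Gross and M. Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. \textbf{154} (2010), 431--508.

\bibitem{KP} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge Univ. Press, 2023.

\bibitem{Kim} J.-L. Kim, \emph{Supercuspidal representations: an exhaustion theorem}, J. Amer. Math. Soc. \textbf{20} (2007), 273--320.

\bibitem{Kot1} R. E. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. \textbf{275} (1986), 365--399.

\bibitem{Kot2} R. E. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. \textbf{127} (1988), 629--646.

\bibitem{Mey} R. Meyer, \emph{Homological algebra for Schwartz algebras of reductive $p$-adic groups}, Noncommutative geometry and number theory, Vieweg, 2006, 263--300.

\bibitem{MS} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. \textbf{647} (2010), 115--150.

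\bibitem{MP1} A. Moy and G. Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994), 393--408.

\bibitem{MP2} A. Moy and G. Prasad, \emph{Jacquet functors and unrefined minimal $K$-types}, Comment. Math. Helv. \textbf{71} (1996), 98--121.

\bibitem{OS} E. Opdam and M. Solleveld, \emph{Extensions of tempered representations}, Geom. Funct. Anal. \textbf{23} (2013), 664--714.

\bibitem{RLYG} M. Reeder, P. Levy, J.-K. Yu and B. H. Gross, \emph{Gradings of positive rank on simple Lie algebras}, Transform. Groups \textbf{17} (2012), 1123--1190.

\bibitem{RY} M. Reeder and J.-K. Yu, \emph{Epipelagic representations and invariant theory}, J. Amer. Math. Soc. \textbf{27} (2014), 437--477.

\bibitem{SS} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES \textbf{85} (1997), 97--191.

\bibitem{Spr} T. A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. \textbf{25} (1974), 159--198.

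\bibitem{Ste} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem{Stevens} S. Stevens, \emph{The supercuspidal representations of $p$-adic classical groups}, Invent. Math. \textbf{172} (2008), 289--352.

\bibitem{Tits} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979, 29--69.

\bibitem{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem{Yang} D. Yang, \emph{Categorical Moy--Prasad theory}, arXiv:2104.12917.

\bibitem{Yu} J.-K. Yu, \emph{Construction of tame supercuspidal representations}, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.

\bibitem{Types} \emph{Types for reductive $p$-adic groups}, preprint, arXiv:2612.43284.

\bibitem{Constr} \emph{Construction of supercuspidal representations}, preprint, arXiv:2612.48707.

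\end{thebibliography}

\end{document}
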